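\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
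\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\str}{\operatorname{str}}

\begin{document}

\title[$p$-dg Canonical Bases and Cluster Algebras]{$p$-dg Canonical Bases and Cluster Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Categorification at prime roots of unity replaces direct sum decompositions by fantastic filtrations. We show that the factors of these filtrations are governed by cluster algebras. For every symmetric Kac--Moody type, we realize the factors as the simple objects of an abelian monoidal category of KLR modules on the projective line. Our main theorem states that, for every cluster monomial on every unipotent cell, the functional which extracts its Laurent coefficient is either zero or the class of a simple object. A divided power monomial is simple precisely when it satisfies Lusztig's tight monomial inequalities, a criterion known to fail for the canonical basis. In types $A_1,\dots,A_4$ this determines all simple objects and proves strong finitarity. Away from cluster monomials, the resulting basis depends on the characteristic, for every prime.
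\end{abstract}

\subjclass[2020]{17B37, 13F60, 18N25}
\keywords{Categorification at roots of unity, fantastic filtrations, KLR algebras, cluster algebras}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The program of Crane--Frenkel \cite{CF} asks for categorifications of quantum groups at roots of unity. Following Khovanov \cite{Kh}, these are sought among categories with a $p$-differential. Khovanov--Qi \cite{KQ} found the appropriate differential on KLR algebras, and Elias--Qi \cite{EQ1,EQ2} carried out the construction for $\mathfrak{sl}_2$.

A differential rarely preserves a direct sum decomposition, so one works with \emph{fantastic filtrations} instead. For $\mathfrak{sl}_2$, and for the positive half of $\mathfrak{sl}_3$ \cite{St}, every monomial has such a filtration by indecomposable projective modules, and the usual canonical basis reappears. Laugwitz--Miemietz \cite{LM} turned this property into an axiom, called strong finitarity, on which their theory of $p$-dg cell $2$-representations rests.

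The axiom cannot be expected in general. Elias--Qi \cite{EQ3} exhibited a decomposable Bott--Samelson bimodule for $S_8$ without any nontrivial fantastic filtration, and predicted that $p$-dg categorification produces a new basis. They later extended the differential to an action of $\mathfrak{sl}_2$, and conjectured that this action controls which morphisms split \cite{EQ4}. This leaves a basic question: which objects take the place of the indecomposable $1$-morphisms, and what are their classes in the quantum group?

We study this question for the positive half of the quantum group and find an answer in terms of cluster algebras. The answer differs from the canonical basis. It also revives an older problem. Lusztig \cite{Lu2} wrote down linear inequalities on the exponents of a divided power monomial and showed that, in small rank, they force the monomial to lie in the canonical basis. This remains true in type $A_4$ \cite{Ma}, but is false in general by examples of Xi and Reineke, see \cite{Re}. In the $p$-dg setting, Lusztig's inequalities turn out to be exactly right.

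\subsection{Summary}

In Section \ref{sec:line}, we integrate the $\mathfrak{sl}_2$-action of \cite{EQ4} by placing KLR algebras on the projective line. Their filtration of morphism spaces by rank one modules becomes a filtration by line bundles. We observe that the monomials generate an \emph{abelian} monoidal category $\cS$ of finite length.

Section \ref{sec:simple} contains the structure theory which we need. Composition series in $\cS$ give fantastic filtrations, and the simple objects give a basis of the positive half of the quantum group. We call it the $p$-dg canonical basis. The induction used here is modelled on the crystal arguments of \cite{KL1,LV}. Throughout, \emph{simple} means simple in $\cS$; we do not classify summands which are stable under the differential alone.

The main results are in Sections \ref{sec:monomials} and \ref{sec:cluster}. Theorem \ref{thm:tight} states that a monomial with positive exponents is simple if and only if it satisfies Lusztig's inequalities. Now let $N^w$ be a unipotent cell and $x^m$ a cluster monomial in a cluster $x$ of $\CC[N^w]$. The assignment
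\[
f\longmapsto \text{coefficient of $x^m$ in the Laurent expansion of $f|_{N^w}$ in $x$}
\]
is a functional on $\CC[N]$, and hence an element of $U(\mathfrak n)$. Theorem \ref{thm:main} and Corollary \ref{cor:main} state that \emph{this element is zero or the class of a simple object}, in every characteristic and every symmetric type. The same holds for quantum Laurent coefficients.

In particular, a cluster monomial does not occur in the Laurent expansion of any other element of the dual basis. This property is familiar among cluster monomials themselves \cite{CKLP} and for the theta basis \cite{GHKK}. It fails for the dual canonical basis. Our inputs from cluster theory are the Chamber Ansatz of Geiss--Leclerc--Schr\"oer \cite{GLS2} and the theorem of Kang--Kashiwara--Kim--Oh \cite{KKKO}.

Section \ref{sec:applications} gives two applications. In types $A_1,\dots,A_4$, the simple objects are the indecomposable projective modules, and the cyclotomic quotients are strongly finitary. For $\widehat{\mathfrak{sl}}_2$, no two characteristics give the same $p$-dg canonical basis. In characteristic zero, its dual restricts on the Kronecker cell to the basis of Sherman--Zelevinsky \cite{SZ}.

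We do not determine the simple objects which are not attached to cluster monomials, apart from this last case. It remains open whether, in characteristic zero, their classes are always dual to theta functions.

\section{KLR algebras on the projective line}\label{sec:line}

In this section, we construct the category $\cS$ and introduce slopes, which are our main tool.

\subsection{KLR algebras}

Let $\Bbbk$ be an algebraically closed field of characteristic $p\geq 0$. Fix a symmetric Cartan datum $(I,\cdot)$ with $i\cdot i=2$, simple roots $\alpha_i$, coroots $h_i$ and fundamental weights $\omega_i$. For $i\neq j$ choose $m_{ij}\in\NN$ with $m_{ij}+m_{ji}=-i\cdot j$, and set $m_{ii}=-1$.

Let $\nu$ be a sum of $n$ simple roots. The {\bf KLR algebra} $R_\nu$ is the graded algebra of operators on $\bigoplus_\bi\Bbbk[x_1,\dots,x_n]1_\bi$, the sum running over words of weight $\nu$, generated by the $1_\bi$, the $x_a$, and
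\[
\psi_a1_\bi=\begin{cases}(x_a-x_{a+1})^{-1}(1-s_a)1_\bi&\text{if }i_a=i_{a+1},\\
(x_{a+1}-x_a)^{m_{i_ai_{a+1}}}s_a1_\bi&\text{otherwise.}\end{cases}
\]
It is free over the polynomial ring with basis $\psi_w1_\bi$, $w\in S_n$.

Under the induction product $\circ$, graded projective left modules categorify Lusztig's integral form $\bff$, see \cite{KL1,KL2,Ro}. Finite-dimensional graded \emph{right} modules categorify its dual, through the graded dimension of $L\otimes_{R_\nu}P$. We write $U$ and $A$ for the specializations at $q=1$, and $\langle P,L\rangle=\dim L\otimes_{R_\nu}P$. Thus $U$ is the divided power form of $U(\mathfrak n)$, which is presented by the Serre relations \cite[33.1]{Lu1}, and $A$ is an integral form of $\CC[N]$.

The letter $L$ always denotes a finite-dimensional graded right module, and $L(i)$ is the one-dimensional module of weight $\alpha_i$. Let $\eps_i(L)$, respectively $\eps_i^*(L)$, be the largest number of letters $i$ at the beginning, respectively the end, of a word of $L$. We use the following facts.
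\begin{enumerate}[(K1)]
\item A simple $L$ with $\eps_i(L)=n$ is a quotient of a module $L(i)^{\circ n}\circ L'$ whose other composition factors have $\eps_i<n$ \cite[Section 3.2]{KL1}.
\item Every simple $L$ is a quotient of some module $L(i_1)\circ\dots\circ L(i_n)$. It is also a submodule of one, since these modules are coinduced \cite[Theorem 2.2]{LV}.
\item If $L$ is simple of weight $\nu$, then $\eps_i(L)+\eps_i^*(L)\geq\langle h_i,\nu\rangle$. If equality holds, then $L(i)\circ L$ and $L\circ L(i)$ are simple \cite[Section 6]{LV}.
\item Every element of the dual canonical basis is the class of a module. For $p=0$ see \cite{Ro,VV}; for $p>0$ reduce a lattice modulo $p$.
\end{enumerate}

\subsection{The sheaf of algebras}

To a word $\bi$ of weight $\nu=\sum\nu_i\alpha_i$ we attach the finite map
\[
\pi\colon X_\bi=(\PP^1)^n\longrightarrow X_\nu=\prod_i\operatorname{Sym}^{\nu_i}\PP^1
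\]
and the line bundle $\cL_\bi=\cO(l_1,\dots,l_n)$, where $l_a=\sum_{b<a}m_{i_ai_b}$. We refer to the factors of $X_\bi$ as {\bf strands}, and write $\cO_b(c)$ for the pullback of $\cO(c)$ from the $b$-th one.

On the complement of a point of $\PP^1$, choose an affine coordinate and a trivialization of $\cO(1)$. Then $R_\nu$ acts on $\bigoplus_\bi\pi_*\cL_\bi$ over the corresponding open subset of $X_\nu$. These open subsets cover $X_\nu$.

\begin{lemma}\label{lem:sheaf}
These algebras glue to an $\SL_2$-equivariant coherent sheaf of algebras $\cR_\nu$ on $X_\nu$. Modulo lower terms in the Bruhat order, $\psi_w1_\bi$ locally generates the line bundle
\[
\bigotimes_{a<b,\ w(a)>w(b)}\cO_b(i_a\cdot i_b)\quad\text{on }X_\bi.
\]
\end{lemma}
\begin{proof}
On an overlap, changing the coordinate multiplies $x_a-x_{a+1}$ by a unit, and changing the trivialization conjugates by a unit. Neither affects the algebra generated by the functions and the $\psi_a$. This proves the first claim.

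The leading term of $\psi_w1_\bi$ is $\pm w\prod(x_a-x_b)^{m_{i_ai_b}}$, with the product running over the inversions of $w$. An inversion $(a,b)$ contributes $\cO_a(m_{i_ai_b})\otimes\cO_b(-m_{i_bi_a})$ to $\cL_\bi^{-1}\otimes w^*\cL_{w\bi}$. The prescribed order along the diagonal contributes $\cO_a(-m_{i_ai_b})\otimes\cO_b(-m_{i_ai_b})$. The product is $\cO_b(i_a\cdot i_b)$.
\end{proof}

All $\cR_\nu$-modules are assumed to be coherent. For such a module $M$, we regard $M_\bi=1_\bi M$ as a sheaf on $X_\bi$. We write $M^\circ$ for the $R_\nu$-module of sections over the chart $\PP^1\setminus\{\infty\}$.

The diagonal torus of $\SL_2$ induces the usual grading on $R_\nu$. The vector field $x^2\frac{d}{dx}$ acts on $\cL_\bi$ by $\sum_a(x_a^2\frac{\del}{\del x_a}-l_ax_a)$. Taking commutators gives the derivation
\[
\del(x_a)=x_a^2,\qquad \del(\psi_a1_\bi)=\delta_{i_a,i_{a+1}}1_\bi-(i_a\cdot i_{a+1})x_a\psi_a1_\bi .
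\]
In simply-laced type, this is the differential of \cite{KQ}. If $M$ is equivariant, then $M^\circ$ is a graded module with a compatible differential. For $p>0$ we have $\del^p=0$, since $\del$ comes from an action of $\mathbb G_a$. So $M^\circ$ is a $p$-dg module.

Induction, restriction and the Mackey filtration \cite[Proposition 2.18]{KL1} are local on $X_\nu$, so they carry over to $\cR_\nu$-modules. Induction is exact and left adjoint to restriction. By Lemma \ref{lem:sheaf}, the grading shifts in the Mackey filtration are replaced by the following {\bf twisting rule}: whenever a strand labelled $j$ moves to the left of a strand labelled $i$, the former is twisted by $\cO(i\cdot j)$.

Set $\rE_i=\cR_{\alpha_i}=\cO_{\PP^1}$. The global sections $x_1^{a_1}\cdots x_n^{a_n}$, $a_k\leq n-k$, of $\cO(n-1,\dots,1,0)$ form a basis of the polynomials over the symmetric polynomials. Hence $\pi_*\cO(n-1,\dots,0)$ is a trivial bundle, and $\cR_{n\alpha_i}$ is its endomorphism sheaf. We denote the $\cR_{n\alpha_i}$-module $\cO(n-1,\dots,0)$ by $\rE_i^{(n)}$. The power $\rE_i^n=\cR_{n\alpha_i}$ is a direct sum of $n!$ copies of it.

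\subsection{The category $\cS$}

We call an $\cR_\nu$-module $M$ {\bf right constant} if every $M_\bi$ is pulled back from the first $n-1$ strands. For $\nu=0$ there is no condition.

\begin{lemma}\label{lem:flat}
If $M$ is right constant, then the $M_\bi$ are vector bundles, all of the same rank. Right constant modules form an abelian category of finite length, which is closed under extensions and under induction.
\end{lemma}
\begin{proof}
Let $z\in X_\bi$ with $z_a\neq z_{a+1}$. The fibre of $M_\bi$ at $z$ is isomorphic to the fibre of $M_{s_a\bi}$ at $s_az$. The isomorphism is induced by $\psi_a$ if $i_a\neq i_{a+1}$, and by $s_a=1-(x_a-x_{a+1})\psi_a$ otherwise.

Now let $z$ be arbitrary. We can replace $z_n$ by a general point without changing the fibre, and then move this strand to the front. After $n$ such steps we reach a general point of $X_\bi$. So the fibre dimension is constant and independent of $\bi$.

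Pullback along a projection with fibre $\PP^1$ is exact and fully faithful, and its image is closed under extensions. Hence right constant modules are closed under kernels, cokernels and extensions, and the rank bounds the length. Finally, each $(M\circ N)_{\mathbf k}$ is filtered by twists of sheaves $M_\bi\boxtimes N_\bj$. The last strand of $\mathbf k$ is the last strand of $\bi$ or of $\bj$, and the twisting rule does not affect it.
\end{proof}

\begin{definition}
We define $\cS$ to be the Serre subcategory of right constant modules generated by all products $\rE_{i_1}\circ\dots\circ\rE_{i_n}$. It is monoidal, and we write $K$ for its Grothendieck ring.
\end{definition}

\subsection{Slopes}

For $M\in\cS$ of weight $\nu$, let $r_iM$ be the restriction of $M$ to $\cO_{\PP^1}\boxtimes\cR_{\nu-\alpha_i}$. We view it as a family of modules parametrized by the first strand, and write $H^k$ for cohomology along this strand. By adjunction, $\Hom(\rE_i\circ T,M)=\Hom(T,H^0r_iM)$. The Mackey filtration reads
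\begin{equation}\label{eq:mackey}
0\to\delta_{ij}\,\cO(n-1)\boxtimes(\rE_i^{(n-1)}\circ M)\to r_i(\rE_j^{(n)}\circ M)\to(\rE_j^{(n)}\circ r_iM)(n\,i\cdot j)\to0 .
\end{equation}

\begin{lemma}\label{lem:HN}
For $M\in\cS$, the family $r_iM$ has a finite filtration with successive subquotients $\cO(c)\boxtimes M_c$, where $M_c\in\cS$ and the integers $c$ decrease.
\end{lemma}
\begin{proof}
The family $Y=r_iM$ is locally free and right constant in the remaining strands. Its fibres $Y_z$, $z\in\PP^1$, lie in $\cS$: taking fibres is exact by Lemma \ref{lem:flat}, and for products of the $\rE_j$ we can use \eqref{eq:mackey}. We treat all families with these properties, by induction on the rank.

Let $c$ be maximal with $T=H^0(Y(-c))\neq0$. The kernel of $T\to Y_z$ is $H^0(Y(-c-1))=0$. So $T$ and $Y_z/T$ lie in $\cS$, and in particular are locally free. Thus $\cO(c)\boxtimes T$ is a subbundle of $Y$. The quotient is a family of the same kind, and its twist by $\cO(-c)$ has no sections.
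\end{proof}

The {\bf slope} $\sigma_i(M)$ is the largest $c$ with $M_c\neq0$, or $-\infty$ if $r_iM=0$. Equivalently, it is the largest $c$ with $H^0(r_iM(-c))\neq0$. It cannot increase on passing to a subobject. Define operators on $K$ by
\[
e_i[M]=\sum_c[M_c],\qquad d_i[M]=\sum_c c\,[M_c].
\]
They are well-defined, since the Euler characteristic of $r_iM(a)$ is $(d_i+(a+1)e_i)[M]$.

\begin{lemma}\label{lem:jordan}
We have $e_id_i-d_ie_i=e_i^2$.
\end{lemma}
\begin{proof}
The family $Y=r_ir_iM$ on $\PP^1\times\PP^1$ is a module over $\cR_{2\alpha_i}$. By Morita theory, $Y=\cO(1,0)\otimes\pi^*\cG$ for a family $\cG$ on $\operatorname{Sym}^2\PP^1$. Exchanging the two strands therefore identifies $Y(-1,-1)$ with $Y(-2,0)$. Taking Euler characteristics, first along the first strand, gives $d_i^2=(d_i+e_i)(d_i-e_i)$.
\end{proof}

\section{Simple objects and fantastic filtrations}\label{sec:simple}

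Here we show that the simple objects of $\cS$ can serve as the factors of fantastic filtrations, and that their classes form a basis.

\subsection{Combinatorics of simple objects}

Fix $i\in I$, which we omit from the notation. Let $\cS^{\geq n}$ be the Serre subcategory generated by all $\rE^{(n)}\circ M$ with $M\in\cS$, and $K^{\geq n}\subset K$ its Grothendieck group. For simple $S$, let $\eps(S)$ be the largest $n$ with $S\in\cS^{\geq n}$.

\begin{proposition}\label{prop:crystal}
Let $N\in\cS$ be simple with $\eps(N)=0$.
\begin{enumerate}[(i)]
\item The object $\rE^{(n)}\circ N$ has exactly one composition factor $f^nN$ with $\eps=n$, and it occurs once. Every simple object is of the form $f^nN$ for a unique pair $(n,N)$.
\item For $n\geq1$, we have $e[f^nN]\equiv[f^{n-1}N]$ and $d[f^nN]\equiv(n-1)[f^{n-1}N]$ modulo $K^{\geq n}$.
\item If $T$ is simple, then every simple quotient of $\rE^k\circ T$ has $\eps=\eps(T)+k$. In particular, $f^nN$ is the head of $\rE^{(n)}\circ N$.
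\item We have $\sigma(N)<0$, and $\sigma(f^nN)=n-1$ for $n\geq1$. Hence, if $k\geq0$ and $\sigma(M)\leq k-1$, then every simple subobject of $M$ has $\eps\leq k$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:mackey}, modulo $K^{\geq n}$ we have
\begin{equation}\label{eq:cong}
e[\rE^{(n)}\circ M]\equiv[\rE^{(n-1)}\circ M],\qquad d[\rE^{(n)}\circ M]\equiv(n-1)[\rE^{(n-1)}\circ M].
\end{equation}
As $e$ is induced by an exact functor, $S\in\cS^{\geq n}$ implies that all $S_c$ lie in $\cS^{\geq n-1}$.

We prove (i) and (ii) by induction on the height, starting with the following claim. Let $S$ be simple with $rS\neq0$, and let $k$ be maximal such that all $S_c$ lie in $\cS^{\geq k}$. If $k\geq1$, then $\eps(S)\geq k+1$.

To see this, write $e[S]\equiv\sum a_N[f^kN]$ and $d[S]\equiv\sum b_N[f^kN]$ modulo $K^{\geq k+1}$. Apply Lemma \ref{lem:jordan} to $[S]$ and reduce modulo $K^{\geq k}$. By (ii) in smaller height, this gives $b_N-(k-1)a_N=a_N$. So some $b_N$ is positive, and $S_c\neq0$ for some $c>0$. Hence $H^0rS$ is nonzero and contains a simple object $T\in\cS^{\geq k}$. By adjunction, $S$ is a quotient of $\rE\circ T\in\cS^{\geq k+1}$. This proves the claim.

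Now let $n\geq1$. By \eqref{eq:cong} and induction, $e[\rE^{(n)}\circ N]\equiv[f^{n-1}N]$ modulo $K^{\geq n}$. So exactly one composition factor $S$ of $\rE^{(n)}\circ N$, counted with multiplicity, has $e[S]\notin K^{\geq n}$. It satisfies $\eps(S)=n$. All other factors have $\eps>n$ by the claim, which applies because of Lemma \ref{lem:flat}. Now \eqref{eq:cong} gives (ii), which shows that $f^nN$ determines $N$. Finally, a simple object with $\eps=n$ is a factor of $\rE^{(n)}\circ N$ for some simple $N$, and necessarily $\eps(N)=0$.

For (iii), let $S$ be a simple quotient of $\rE^k\circ T$. Clearly $\eps(S)\geq\eps(T)+k$. By adjunction, $T$ embeds in $(H^0r)^kS$, whose composition factors have $\eps\geq\eps(S)-k$.

For (iv), let $S=f^nN$. If $n\geq1$, then (ii) shows that $f^{n-1}N$ occurs in $S_c$ exactly for $c=n-1$. Suppose $c=\sigma(S)\geq0$, and let $T\subset S_c$ be simple. Then $T$ embeds in $H^0rS$, so $\eps(T)=n-1$ by (iii). By (ii), $T=f^{n-1}N$ and $c=n-1$.
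\end{proof}

The radical of an equivariant object of $\cS$ is stable under $\SL_2$. Every simple object of nonzero weight has $\eps_i\geq1$ for some $i$. So (iii) shows inductively that every simple object is equivariant. The equivariant structure is unique, because $\SL_2$ has no nontrivial characters.

\subsection{The $p$-dg canonical basis}

\begin{proposition}\label{prop:proj}
For every $M\in\cS$, the $R_\nu$-module $M^\circ$ is projective.
\end{proposition}
\begin{proof}
We use induction on the height, and may assume that $M=S$ is simple with $\eps_i(S)\geq1$. Set $T_k(L)=\Tor_k^{R_\nu}(L,S^\circ)$. As $S^\circ$ is graded and finitely generated, it suffices to show that $T_1(L)=0$ for all simple $L$.

If $L=L(i)\circ L'$, then $T_k(L)=\Tor_k(L',Y_0^\circ)$, where $Y_0\in\cS$ is the fibre of $r_iS$ at $0$. This vanishes for $k>0$ by induction.

If $\eps_i(L)=0$, then $\Tor_k(L,(\rE_i\circ M')^\circ)=0$ for all $k$ and $M'$. By Proposition \ref{prop:crystal}(iii), every simple object of $\cS^{\geq1}$ is a quotient of some $\rE_i\circ M'$, with kernel in $\cS^{\geq1}$. Induction on $k$ shows that $\Tor_k(L,(-)^\circ)$ vanishes on $\cS^{\geq1}$.

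These two cases and (K1) give $T_k(L)=0$ for $k>\eps_i(L)$, by induction on $\eps_i(L)$. So $T_k$ vanishes identically for large $k$. By (K2), a simple $L$ embeds in a module $C=L(i_1)\circ\dots\circ L(i_n)$. We have $T_k(C)=0$ for $k>0$ by Lemma \ref{lem:flat}. Hence $T_k(L)\cong T_{k+1}(C/L)$ for $k\geq1$, and descending induction on $k$ finishes the proof.
\end{proof}

For projective modules with differential, a {\bf fantastic filtration} \cite{EQ1,LM} by given modules is a finite $\del$-stable filtration whose subquotients are isomorphic to the given modules, compatibly with $\del$.

\begin{theorem}\label{thm:basis}
Let $S$ run over the simple objects of $\cS$.
\begin{enumerate}[(i)]
\item If $M\in\cS$ is equivariant, then $M^\circ$ has a fantastic filtration by grading shifts of the $S^\circ$. This applies to all products of divided powers.
\item The map $[M]\mapsto[M^\circ]$ is an isomorphism $K\cong U$, and the graded classes $[S^\circ]$ form a basis of $\bff$.
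\end{enumerate}
\end{theorem}
\begin{proof}
The layers of the socle filtration of $M$ are sums of objects $W_S\otimes S$, with $W_S$ an $\SL_2$-module. Choosing in each $W_S$ a flag which is stable under the Borel subgroup fixing $0$ proves (i).

The map $K\to U$ is a surjective ring homomorphism. By Proposition \ref{prop:crystal}(i), the $[\rE_i^{(n)}]$ generate $K$. Since $K$ is torsion-free, it remains to verify the Serre relations in $K$. Let $i\neq j$ and $r=-i\cdot j$. A simple object of weight $\alpha_j+(r+1)\alpha_i$ is $f_i^nN$, where $\eps_i(N)=0$ and hence $\eps_j(N)=1$. So $N=\rE_j\circ\rE_i^{(k)}$ for some $k$. For $k\geq1$ this object has $\sigma_i=k-1-r$, which forces $k\leq r$. Thus $K$ has rank at most $r+1$ in this weight, which is the rank of $U$. So $K\to U$ is injective in this weight, and the Serre relation holds in $K$.

The classes $[S^\circ]$ span $\bff$ by (i), and in each weight their number is the rank of $\bff$.
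\end{proof}

We call $\{[S^\circ]\}$ the {\bf $p$-dg canonical basis}, also when $p=0$. We write $\{b_S\}$ for the dual basis of $A$.

\subsection{The action of finite-dimensional modules}

Let $L$ have weight $\mu$. We regard it as a sheaf supported at the point of $X_\mu$ where all strands are at $0$. For $M\in\cS$ of weight $\mu+\nu$, set
\[
\rF_LM=L\otimes_{\cR_\mu}\Res_{\mu,\nu}M .
\]
Then $\rF_{L\circ L'}=\rF_{L'}\rF_L$ and $\langle\rF_LM,L'\rangle=\langle M,L\circ L'\rangle$. Moreover, $\rF_{L(i)}M$ is the fibre of $r_iM$ at $0$.

\begin{lemma}\label{lem:positive}
The functor $\rF_L$ is exact on $\cS$ and takes values in $\cS$. Hence $[L]\,b_S$ is a nonnegative integer combination of the $b_{S'}$. In the graded setting, the coefficients lie in $\NN[q^{\pm1}]$.
\end{lemma}
\begin{proof}
The higher $\Tor$ sheaves of $L$ and $\Res_{\mu,\nu}M$ are right constant, hence locally free. They vanish on the affine chart by Proposition \ref{prop:proj}, so they vanish everywhere. Thus $\rF_LM$ is exact in both variables. By (K2), for simple $L$ it is a quotient of $\rF_{L(i_n)}\cdots\rF_{L(i_1)}M\in\cS$.

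The coefficient of $b_{S'}$ in $[L]\,b_S$ is the multiplicity $[\rF_LS':S]$. The object $\rF_LS'$ is equivariant for the diagonal torus, so the multiplicity spaces in its socle filtration are graded. This gives the last claim.
\end{proof}

\section{Monomials}\label{sec:monomials}

In this section, we decide which monomials are simple, and show that the dual basis is compatible with localization to unipotent cells. Fix a word $\bi=(i_1,\dots,i_\ell)$. For $a\in\NN^\ell$, set
\[
\Delta(a)=\rE_{i_1}^{(a_1)}\circ\dots\circ\rE_{i_\ell}^{(a_\ell)},\qquad
\varphi(f)=\sum_a\langle\Delta(a),f\rangle\,t^a\quad(f\in A).
\]
The ring homomorphism $\varphi\colon A\to\ZZ[t_1,\dots,t_\ell]$ is the pullback along the product of one-parameter subgroups $x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)$. The coefficients of $\varphi(b_S)$ are the multiplicities $[\Delta(a):S]$. We write $\Delta'$ and $\varphi'$ for the same constructions applied to $(i_2,\dots,i_\ell)$, and $\epsilon_k$ for the standard basis vectors.

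\subsection{Strings}

If $\varphi(b_S)\neq0$, the {\bf string} $\str(S)$ is its leading exponent in the lexicographic order.

\begin{lemma}\label{lem:string}
Let $S=f_{i_1}^nN$ with $\varphi(b_S)\neq0$. Then $\varphi'(b_N)\neq0$ and $\str(S)=(n,\str(N))$. The leading coefficient of $\varphi(b_S)$ is $1$, and $\str(S)$ determines $S$.
\end{lemma}
\begin{proof}
Let $S$ occur in $\Delta(a)$. By Proposition \ref{prop:crystal}(ii), $N$ occurs in $e_{i_1}^n[\Delta(a)]$, which by \eqref{eq:mackey} is a sum of classes $[\Delta(a')]$. As $\eps_{i_1}(N)=0$, it occurs in one with $a_1'=0$. Furthermore, $a_1\leq n$. For any $a$ with $a_1=n$, Proposition \ref{prop:crystal}(i) gives $[\Delta(a):S]=[\Delta'(a_2,\dots,a_\ell):N]$. The lemma follows by induction on $\ell$.
\end{proof}

\subsection{Lusztig's inequalities}

Let $k^+$ be the next position after $k$ with the same letter. Whenever it exists, set
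\[
c_k(a)=a_k+a_{k^+}+\sum_{k<l<k^+}(i_k\cdot i_l)\,a_l .
\]
Lusztig's inequalities \cite{Lu2} are $c_k(a)\leq0$ for all such $k$.

\begin{theorem}\label{thm:tight}
If $a\in\NN^\ell$ satisfies Lusztig's inequalities, then $\Delta(a)$ is simple with string $a$. Conversely, if all $a_k$ are positive and $\Delta(a)$ is simple, then $a$ satisfies Lusztig's inequalities.
\end{theorem}
\begin{proof}
Let $i=i_1$ and $N=\Delta'(a_2,\dots,a_\ell)$. By \eqref{eq:mackey}, $r_i\Delta(a)$ is filtered by the families
\begin{equation}\label{eq:layers}
\cO(\tau_k)\boxtimes\Delta(a-\epsilon_k),\qquad \tau_k=a_k-1+\sum_{l<k}(i\cdot i_l)a_l,
\end{equation}
where $i_k=i$ and $a_k>0$. Observe that $\tau_1=a_1-1$ and $\tau_{k^+}-\tau_k=c_k(a)$.

Assume the inequalities. Then $N$ is simple by induction, and $\sigma_i(\Delta(a))\leq a_1-1$. By Proposition \ref{prop:crystal}(iv), every simple subobject of $\Delta(a)$ has $\eps_i\leq a_1$. This forces $\eps_i(N)=0$. The radical of $\Delta(a)$ then lies in $\cS^{\geq a_1+1}$, so it is zero.

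Conversely, suppose that $\Delta(a)$ is simple and some $c_k(a)$ is positive. Since induction is exact, the submonomial from $k$ to $k^+$ is simple too. So we may assume $k=1$ and $k^+=\ell$. Write the simple object $N$ as $f_i^jN_0$. Then $f_i^{a_1+j}N_0$ occurs $\binom{a_1+j}{j}$ times in $\Delta(a)$, so $j=0$. Hence $\sigma_i(\Delta(a))=a_1-1$, and $(d_i-(a_1-1)e_i)[\Delta(a)]$ has nonpositive coefficients in the basis of simple objects. By \eqref{eq:layers}, this class is $c_1(a)[\Delta(a-\epsilon_\ell)]$, a contradiction.
\end{proof}

\subsection{Frozen variables}

From now on, $\bi$ is a reduced word for a Weyl group element $w$. For an integral weight $\lambda$, define $v(\lambda)\in\ZZ^\ell$ by
\begin{equation}\label{eq:v}
v(\lambda)_k=\langle h_{i_k},s_{i_{k+1}}\cdots s_{i_\ell}\lambda\rangle=\langle h_{i_k},\lambda\rangle-\sum_{l>k}(i_k\cdot i_l)\,v(\lambda)_l .
\end{equation}
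These vectors lie in the kernel of the surjective linear map $c=(c_k)_k$. They exhaust it: an element of the kernel is determined by its entries at the last occurrence of each letter, and for $v(\lambda)$ these entries depend unitriangularly on $\lambda$.

Let $\lambda$ be dominant, and let $U$ act on the integrable module $V(\lambda)$ by lowering operators. The cyclotomic quotient of weight $\lambda-w\lambda$ has a unique simple module $D_\lambda$. Its class is the matrix coefficient from the highest weight vector to the extremal vector of weight $w\lambda$ \cite{KK}. We have
\begin{equation}\label{eq:minor}
\varphi(D_\lambda)=t^{v(\lambda)}.
\end{equation}
Indeed, put $w'=s_{i_1}w$. A monomial $\Delta(a)$ can contribute only if $w\lambda+a_1\alpha_{i_1}$ is a weight of the Demazure module for $w'$. This forces $a_1=v(\lambda)_1$, and induction applies.

\begin{lemma}\label{lem:commute}
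Let $i=i_1$ and $D=D_\lambda$. For every $M\in\cS$, we have $\sigma_i(\rF_DM)\leq\sigma_i(M)-v(\lambda)_1$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ and $\mathcal B$ be the right modules induced from $\cO_{\PP^1}\boxtimes D$ and $D\boxtimes\cO_{\PP^1}$. They are vector bundles on $\PP^1$ whose fibres are modules. Tensoring them with the restriction of $M$ gives $\rF_D(r_iM)$ and $r_i(\rF_DM)$, respectively.

The intertwiners of \cite[Section 1]{KKK} move a strand at $z\neq0$ invertibly past the strands at $0$. They identify $\mathcal A$ and $\mathcal B$ generically. They also show that the fibres at $z\neq0$ are simple: any nonzero submodule meets the generalized weight space $\Bbbk_z\boxtimes D$, respectively $D\boxtimes\Bbbk_z$, which is simple and generates the fibre. The fibres at $0$ are simple by (K3), since $\eps_i(D)=v(\lambda)_1=-\langle h_i,w\lambda\rangle$ and $\eps_i^*(D)\leq\langle h_i,\lambda\rangle$.

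Near any point, we can rescale the generic isomorphism by a power of a local parameter so that it is regular and nonzero on the fibre. It is then invertible there. Hence $\mathcal B\cong\mathcal A(s)$ for some integer $s$, and
\[
r_i(\rF_DM)\cong\rF_D(r_iM)(s)\quad\text{for all }M .
\]
To find $s$, take $M=\Delta(v(\lambda)+\epsilon_1)$. By \eqref{eq:minor}, $\rF_DM=\rE_i$, so the left side is $\cO$. By \eqref{eq:layers} and \eqref{eq:minor}, $\rF_D(r_iM)=\cO(v(\lambda)_1)$. So $s=-v(\lambda)_1$. For general $M$, it follows that $r_i(\rF_DM)$ is filtered by the families $\cO(c+s)\boxtimes\rF_DM_c$.
\end{proof}

\begin{proposition}\label{prop:frozen}
Let $S$ be simple with $\varphi(b_S)\neq0$. Then $\rF_{D_\lambda}S$ is either zero, or simple with string $\str(S)-v(\lambda)$.
\end{proposition}
\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. Set $i=i_1$, $D=D_\lambda$, $u=v(\lambda)_1$, and let $D'$ be the analogue of $D$ for $w'$. Write $S=f_i^nN$ and $k=n-u$. By Lemma \ref{lem:string} and induction, the statement holds for $N'=\rF_{D'}N$.

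Let $D_j$ be the module obtained from $D$ by restricting to words which begin with $j$ letters $i$, and forgetting these strands. The Mackey filtration gives exact sequences
\[
\rF_{D_{j+1}}T\longrightarrow\rF_{D_j}(\rE_i\circ T)\longrightarrow\rE_i\circ\rF_{D_j}T\longrightarrow0 .
\]
For $j\neq u$ we have $\varphi'(D_j)=0$ by \eqref{eq:minor}. So $\rF_{D_j}$ kills every $\Delta'(a)$, and hence kills $N$. Moreover, $[D_u]=u!\,[D']$. Therefore $\rF_D(\rE_i^n\circ N)$ has a filtration by $\binom nu u!$ quotients of $\rE_i^k\circ N'$.

Assume that $M=\rF_DS$ is nonzero. Since $\rE_i^n\circ N$ maps onto $n!$ copies of $S$, we conclude that $k\geq0$, that $N'$ is simple, and that
\begin{enumerate}[(a)]
\item the composition multiplicities of $M$ are at most those of $\rE_i^{(k)}\circ N'$;
\item every simple quotient of $M$ is a quotient of $\rE_i^k\circ N'$.
\end{enumerate}
By Lemma \ref{lem:commute}, $\sigma_i(M)\leq k-1$. So every simple subobject of $M$ has $\eps_i\leq k$. By (a), this forces $\eps_i(N')=0$, and the socle of $M$ is $f_i^kN'$, which occurs only once in $M$. By (b) and Proposition \ref{prop:crystal}(iii), it is also the head of $M$. Hence $M=f_i^kN'$. It occurs in a monomial for $\bi$, and Lemma \ref{lem:string} gives its string.
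\end{proof}

Let $A^w\subset\ZZ[t_1^{\pm1},\dots,t_\ell^{\pm1}]$ be the localization of $\varphi(A)$ at the monomials $t^{v(\lambda)}$. Set
\[
\fB=\{t^{-v(\lambda)}\varphi(b_S)\mid\lambda\text{ dominant},\ \varphi(b_S)\neq0\}.
\]

\begin{proposition}\label{prop:B}
The set $\fB$ is a basis of $A^w$, stable under multiplication by $t^{\pm v(\lambda)}$, with the following properties.
\begin{enumerate}[(i)]
\item Its elements have nonnegative coefficients, and taking leading exponents is a bijection $\fB\to\ZZ^\ell$.
\item For every module $L$, we have $\varphi(L)\fB\subset\NN\fB$.
\item It contains $1$, and all its other elements have constant term zero.
\end{enumerate}
\end{proposition}
\begin{proof}
For dominant $\lambda$, we have $t^{v(\lambda)}\varphi(b_T)=\sum_S[\rF_{D_\lambda}S:T]\,\varphi(b_S)$. If $\varphi(b_T)\neq0$, then by Proposition \ref{prop:frozen} and Lemma \ref{lem:string} the right side is a single $\varphi(b_S)$. So $\fB$ is stable under $t^{\pm v(\lambda)}$, its elements have distinct leading exponents, and it is a basis. Part (ii) follows from Lemma \ref{lem:positive}.

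By Theorem \ref{thm:tight}, $\Delta(v(\lambda))$ is simple for dominant $\lambda$. So only one of the $\varphi(b_S)$ involves the monomial $t^{v(\lambda)}$, namely $t^{v(\lambda)}\cdot1$. This proves (iii).

It remains to show that the set $\Gamma$ of leading exponents is $\ZZ^\ell$. It is a monoid, since $A^w$ is a ring, and it contains $\ker c$. For regular dominant $\lambda$, all entries of $v(\lambda)$ are positive. So Theorem \ref{thm:tight} shows that $\Gamma$ contains every $a$ with $c(a)\leq0$. Now suppose $k^+$ exists. Form $v(\omega_{i_k})$ for the word $(i_1,\dots,i_k)$ and extend it by zeros to $a\in\NN^\ell$. This is a string, by Theorem \ref{thm:tight} for the shorter word and Lemma \ref{lem:string}. By \eqref{eq:v}, $c(a)=\epsilon_k$. Hence $\Gamma=\ZZ^\ell$.
\end{proof}

\section{Simple objects attached to cluster monomials}\label{sec:cluster}

\subsection{Unipotent cells}

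The algebra $\CC\otimes A^w$ is the coordinate ring of the unipotent cell $N^w$. We use the following results, noting that words are read from right to left in \cite{GLS1,GLS2}.
\begin{enumerate}[(C1)]
\item The algebra $\CC\otimes A^w$ is a cluster algebra with exchange matrices of full rank. Its frozen variables are the $t^{v(\omega_i)}$ for $i$ occurring in $\bi$, and they are inverted \cite{GLS1}.
\item There is a cluster which consists of monomials in $t_1,\dots,t_\ell$ and generates the group of all Laurent monomials in these variables \cite[Section 1.3, Theorems 2 and 3]{GLS2}.
\item Every cluster variable is the image under $\varphi$ of an element of the dual canonical basis \cite{KKKO}.
\end{enumerate}
Clusters include the frozen variables. A {\bf cluster monomial} in a cluster $x$ is a Laurent monomial $x^m$ whose exponents at the mutable variables are nonnegative. By the Laurent phenomenon, every element of $A^w$ is a Laurent polynomial in every cluster.

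\subsection{Laurent coefficients}

\begin{theorem}\label{thm:main}
Let $x$ be any cluster.
\begin{enumerate}[(i)]
\item Every cluster monomial $x^m$ belongs to $\fB$.
\item Every element of $\fB$ is a Laurent polynomial in $x$ with coefficients in $\NN$.
\item A cluster monomial $x^m$ does not occur in the expansion in $x$ of any other element of $\fB$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (C3), (K4) and Proposition \ref{prop:B}, multiplication by any cluster monomial preserves $\NN\fB$. In particular, cluster monomials lie in $\NN\fB$.

For a fixed cluster, (i) implies (ii). Indeed, for $b\in\fB$ and large $m$, the element $x^mb\in\NN\fB$ is a polynomial in $x$. By (i), its coefficients are its coordinates in $\fB$.

Part (i) holds for the cluster in (C2), because a monomial in $t$ is not a sum of several elements of $\fB$. Assume (i) for $x$, and consider a mutation $x_kx_k'=M_1+M_2$. Here $M_1\neq M_2$ by (C1). Write a cluster monomial of the new cluster as
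\[
y\,(x_k')^a=x_k^{-a}\,y\,(M_1+M_2)^a=b_1+\dots+b_s,\qquad b_j\in\fB,
\]
where $y$ is a Laurent monomial in the other variables. By (ii) for $x$, we have $b_j=x_k^{-a}g_j$, where every monomial of $g_j$ occurs in $y(M_1+M_2)^a$. Since $b_j$ is Laurent in the new cluster, $g_j$ is divisible by $(M_1+M_2)^a$. Comparing Newton polytopes shows that $b_j$ is a positive integer multiple of $y(x_k')^a$. Hence $s=1$. This proves (i) and (ii) for all clusters.

The constant term of an element of $A^w$ is the same in every cluster. To see this, write the element as $\sum_jg_jx_k^j$, with $g_j$ Laurent in the other variables. Its expansion after mutation is $\sum_jg_j(M_1+M_2)^j(x_k')^{-j}$, with the same term $g_0$.

Now let $b\in\fB$ be different from $x^m$. By Proposition \ref{prop:B}(i), there is $b'\in\fB$ such that $x^mb'$ and $b$ have the same leading exponent in $t$. Then $b'\neq1$ and
\[
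x^mb'\in b+\NN\fB .
\]
Take the coefficient of $x^m$. On the left we get the constant term of $b'$, which is zero by Proposition \ref{prop:B}(iii). On the right every summand contributes a nonnegative number, by (ii). So the contribution of $b$ is zero.
\end{proof}

There is a quantum version of $A^w$, obtained from the dual of $\bff$ by factoring out the annihilator of the $\Delta(a)$ and inverting the $[D_\lambda]$. Over $\mathbb Q(q^{1/2})$ it is a quantum cluster algebra \cite{GLS3,KO}. Up to powers of $q^{1/2}$, its quantum cluster variables again come from the dual canonical basis \cite{KKKO}.

\begin{corollary}\label{cor:main}
Let $x^m$ be a cluster monomial, and let $\kappa\in U$ send $f\in A$ to the coefficient of $x^m$ in $\varphi(f)$. If $x^m\notin\varphi(A)$, then $\kappa=0$. Otherwise, $\kappa$ is the class of a simple object $S\in\cS$, and the following hold.
\begin{enumerate}[(i)]
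\item For simple $L$, the multiplicity in $S^\circ$ of the indecomposable projective module dual to $L$ is the coefficient of $x^m$ in $\varphi(L)$.
\item Up to a power of $q^{1/2}$, the graded class $[S^\circ]\in\bff$ is the functional which extracts the corresponding quantum Laurent coefficient.
\end{enumerate}
\end{corollary}
\begin{proof}
The nonzero $\varphi(b_S)$ form a subset of $\fB$ which spans $\varphi(A)$. By Theorem \ref{thm:main}, $\kappa(b_S)=1$ if $\varphi(b_S)=x^m$, and $\kappa(b_S)=0$ otherwise. This proves the first statement, and (i) is the equality $\langle S^\circ,L\rangle=\kappa([L])$.

For (ii), multiply the graded version of some $b_{S'}$ by a quantum cluster monomial with nonnegative exponents. By Lemma \ref{lem:positive}, the product has coordinates in $\NN[q^{\pm1/2}]$. Such a coordinate vanishes, or is a power of $q^{1/2}$, precisely when its value at $q=1$ is $0$, respectively $1$. Taking $b_{S'}=1$ shows that these quantum cluster monomials are basis elements, up to powers of $q^{1/2}$. Taking large exponents then shows that the quantum Laurent coefficients of $b_{S'}$ lie in $\NN[q^{\pm1/2}]$ and specialize to the classical ones. So (ii) follows from the case $q=1$.
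\end{proof}

\section{Applications in finite and affine type}\label{sec:applications}

\subsection{Strong finitarity}

Recall from \cite{LM} that a locally finite $p$-dg category is strongly finitary if it has finitely many $\Bbbk$-indecomposable objects up to $p$-dg isomorphism and shift, and every object has a fantastic filtration by them. The following extends the results of \cite{KQ,St} from types $A_1$ and $A_2$.

\begin{theorem}\label{thm:finite}
In types $A_1,\dots,A_4$, the modules $S^\circ$ are the indecomposable projective modules, up to shift. So every monomial has a fantastic filtration by indecomposable projective modules. For $p>0$, the sums of shifts of the monomials and of the $S^\circ$ give a strongly finitary $p$-dg category over every cyclotomic quotient of $R_\nu$.
\end{theorem}
\begin{proof}
Let $w$ be the longest element, so that $\varphi$ is injective. In these types, the cluster monomials with nonnegative exponents form a basis of $\CC[N]$, see \cite{GLS0,GLS1}. By Theorem \ref{thm:main}, they are the $b_S$. So every $b_S$ is a nonnegative integer combination of classes of simple modules. The converse holds by Lemma \ref{lem:positive}. Two mutually inverse matrices over $\NN$ are permutation matrices, which proves the first claim. The rest follows from Theorem \ref{thm:basis}(i), as cyclotomic ideals are $\del$-stable.
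\end{proof}

In general, $S^\circ$ can be decomposable. By Theorem \ref{thm:tight}, every monomial which satisfies Lusztig's inequalities but is not in the canonical basis, such as those in \cite{Re}, gives an example for $p=0$.

\subsection{Dependence on the characteristic}

The classes in Corollary \ref{cor:main} do not depend on $p$. We now show that the remaining ones can. Let $I=\{1,2\}$ with $1\cdot2=-2$, and write $\theta_i$ for the class of $\rE_i$.

\begin{theorem}\label{thm:char}
Let $n\geq1$. The element
\[
\theta_1^{(n)}\bigl(\theta_2^{(n)}\theta_1\theta_2-(n-1)\,\theta_2^{(n+1)}\theta_1\bigr)\in U
\]
is the class of a simple object if and only if $n\neq0$ in $\Bbbk$. In particular, no two characteristics give the same $p$-dg canonical basis.
\end{theorem}
\begin{proof}
We first make a computation in rank one. By Morita theory, $\cR_{(n+1)\alpha_i}$-modules correspond to sheaves $\cG$ on $\PP^{n+1}$, with $\rE_i^{(n+1)}$ corresponding to $\cO$. Let $\rho\colon\PP^n\times\PP^1\to\PP^{n+1}$ be the addition of divisors. Restriction sends $\cG$ to $\rho^*\cG\otimes\cO(1,0)$. By adjunction,
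\begin{equation}\label{eq:rankone}
\rE_i^{(n)}\circ\cO(c)\quad\text{corresponds to}\quad(\rho_*\cO(1,-c))^\vee .
\end{equation}
For $c=0$, this gives $\rE_i^{(n)}\circ\rE_i=W\otimes\rE_i^{(n+1)}$ with $W=\Gamma(\PP^n,\cO(1))^*=\Gamma(\PP^1,\cO(n))$. For $c=-n$ it gives $\rho_*\cO$, because $\cO(1,n)$ is the relative dualizing sheaf of $\rho$.

Let $X$ be the simple head of $M=\rE_2^{(n)}\circ\rE_1\circ\rE_2$. By Proposition \ref{prop:crystal}, all other composition factors are isomorphic to $Z=\rE_2^{(n+1)}\circ\rE_1$. For the word $(2,1,2)$, the cluster monomial $t_1^2t_2(t_1+t_3)^{n-1}$ has leading exponent $\str(Z)$, so it equals $\varphi(b_Z)$. Hence $[M:Z]=n-1$, and the element in the theorem is the class of $Y=\rE_1^{(n)}\circ X$.

By \eqref{eq:mackey},
\[
r_1M=(W\otimes\cO(-2n))\boxtimes\rE_2^{(n+1)},\qquad r_1Z=\cO(-2n-2)\boxtimes\rE_2^{(n+1)} .
\]
So the radical of $M$ defines an equivariant subbundle $V\otimes\cO(-2)\subset W\otimes\cO$, with $V$ an $\SL_2$-module of dimension $n-1$. The degrees of its fibre at $0$ add up to $2(n-1)$. The basis vectors $x^j$ of $W$ have degrees $2j-n$, so this fibre must be spanned by $x^2,\dots,x^n$. The quotient is therefore the bundle $J$ of first order jets of $\cO(n)$, and
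\[
r_1X=J(-2n)\boxtimes\rE_2^{(n+1)}.
\]
The extension $0\to\cO(n-2)\to J\to\cO(n)\to0$ has class $\pm n$. Thus $J\cong\cO(n-1)^{\oplus2}$ if $n\neq0$ in $\Bbbk$, and $J\cong\cO(n)\oplus\cO(n-2)$ otherwise. In both cases, $\eps_1(X)=0$.

In the first case, \eqref{eq:mackey} gives $\sigma_1(Y)\leq n-1$. So $Y$ has no simple subobject with $\eps_1>n$, and its radical is zero.

In the second case, consider the simple object $Z'=\rE_1^{(n+1)}\circ\rE_2^{(n+1)}$. By adjunction,
\[
\Hom(Z',Y)=\Hom\bigl(\rE_1^{(n+1)},\rE_1^{(n)}\circ J(-2n)\bigr).
\]
By \eqref{eq:rankone}, the summand $\cO(-n)$ of $J(-2n)$ contributes $\Gamma(\rho_*\cO)\neq0$. So $Y$ has the composition factor $Z'$ in addition to $f_1^nX$.
\end{proof}

Finally, take $\bi=(1,2,1,2)$. Let $z=t_1t_2+t_1t_4+t_3t_4$, which is the image of the one-dimensional module with word $(1,2)$. Let $P=t_1t_2t_3t_4$, a Laurent monomial in the frozen variables. Define Chebyshev polynomials of the first kind by
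\[
T_0=2,\qquad T_1=z,\qquad T_{n+1}=zT_n-PT_{n-1}.
\]
Setting the frozen variables equal to $1$ is injective on each weight space of $A^w$, and yields the Kronecker cluster algebra. By Sherman--Zelevinsky \cite{SZ}, the cluster monomials and the frozen multiples of the $T_n$, $n\geq1$, therefore form a basis $\fB'$. Moreover, $\NN\fB'$ consists exactly of the elements with nonnegative integer Laurent coefficients in every cluster.

\begin{corollary}
If $p=0$, then $\fB=\fB'$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, $\fB\subset\NN\fB'$ and $\fB$ contains the cluster monomials. Since $z\in\NN\fB$, we get $T_1\in\fB$. Assume $T_n\in\fB$. Then $T_{n+1}+PT_{n-1}=zT_n\in\NN\fB$, so $\fB$ contains $b=T_{n+1}+\gamma PT_{n-1}$ for some $\gamma\geq0$. Its leading exponent shows that $b=\varphi(b_{Z'})$, in the notation of the previous proof.

The leading monomial of $PT_{n-1}$ is $t_1^nt_2^nt_3t_4$. Its coefficient in $b$ is $[\rE_1^{(n)}\circ M:Z']$. But $\rE_1^{(n)}\circ M$ is filtered by $Y$ and copies of $\rE_1^{(n)}\circ Z$. These are simple with $\eps_1=n$, by Theorems \ref{thm:char} and \ref{thm:tight}. So the coefficient vanishes and $\gamma=0$.
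\end{proof}

By contrast, the dual canonical basis of this cell is given by Chebyshev polynomials of the second kind \cite{La}.

\begin{thebibliography}{99999}
\bibitem[CKLP]{CKLP} G.~Cerulli Irelli, B.~Keller, D.~Labardini-Fragoso, P.-G.~Plamondon. Linear independence of cluster monomials for skew-symmetric cluster algebras. Compos. Math. {\bf 149} (2013).
\bibitem[CF]{CF} L.~Crane, I.~Frenkel. Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases. J. Math. Phys. {\bf 35} (1994).
\bibitem[EQ1]{EQ1} B.~Elias, Y.~Qi. An approach to categorification of some small quantum groups II. Adv. Math. {\bf 288} (2016).
\bibitem[EQ2]{EQ2} B.~Elias, Y.~Qi. A categorification of quantum $\mathfrak{sl}(2)$ at prime roots of unity. Adv. Math. {\bf 299} (2016).
\bibitem[EQ3]{EQ3} B.~Elias, Y.~Qi. Categorifying Hecke algebras at prime roots of unity, part I. arXiv:2005.03128.
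\bibitem[EQ4]{EQ4} B.~Elias, Y.~Qi. Actions of $\mathfrak{sl}_2$ on algebras appearing in categorification. arXiv:2103.00048.
\bibitem[GLS0]{GLS0} C.~Geiss, B.~Leclerc, J.~Schr\"oer. Semicanonical bases and preprojective algebras. Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005).
\bibitem[GLS1]{GLS1} C.~Geiss, B.~Leclerc, J.~Schr\"oer. Kac--Moody groups and cluster algebras. Adv. Math. {\bf 228} (2011).
\bibitem[GLS2]{GLS2} C.~Geiss, B.~Leclerc, J.~Schr\"oer. Generic bases for cluster algebras and the Chamber Ansatz. J. Amer. Math. Soc. {\bf 25} (2012).
\bibitem[GLS3]{GLS3} C.~Geiss, B.~Leclerc, J.~Schr\"oer. Cluster structures on quantum coordinate rings. Selecta Math. {\bf 19} (2013).
\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, M.~Kontsevich. Canonical bases for cluster algebras. J. Amer. Math. Soc. {\bf 31} (2018).
\bibitem[KK]{KK} S.-J.~Kang, M.~Kashiwara. Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras. Invent. Math. {\bf 190} (2012).
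\bibitem[KKK]{KKK} S.-J.~Kang, M.~Kashiwara, M.~Kim. Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras. Invent. Math. {\bf 211} (2018).
\bibitem[KKKO]{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh. Monoidal categorification of cluster algebras. J. Amer. Math. Soc. {\bf 31} (2018).
\bibitem[Kh]{Kh} M.~Khovanov. Hopfological algebra and categorification at a root of unity: the first steps. J. Knot Theory Ramifications {\bf 25} (2016).
\bibitem[KL1]{KL1} M.~Khovanov, A.~Lauda. A diagrammatic approach to categorification of quantum groups I. Represent. Theory {\bf 13} (2009).
\bibitem[KL2]{KL2} M.~Khovanov, A.~Lauda. A diagrammatic approach to categorification of quantum groups II. Trans. Amer. Math. Soc. {\bf 363} (2011).
\bibitem[KQ]{KQ} M.~Khovanov, Y.~Qi. An approach to categorification of some small quantum groups. Quantum Topol. {\bf 6} (2015).
\bibitem[KO]{KO} Y.~Kimura, H.~Oya. Twist automorphisms on quantum unipotent cells and dual canonical bases. arXiv:1701.02268.
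\bibitem[La]{La} P.~Lampe. A quantum cluster algebra of Kronecker type and the dual canonical basis. Int. Math. Res. Not. (2011).
\bibitem[LV]{LV} A.~Lauda, M.~Vazirani. Crystals from categorified quantum groups. Adv. Math. {\bf 228} (2011).
\bibitem[LM]{LM} R.~Laugwitz, V.~Miemietz. Cell $2$-representations and categorification at prime roots of unity. Adv. Math. {\bf 361} (2020).
\bibitem[Lu1]{Lu1} G.~Lusztig. Introduction to Quantum Groups. Birkh\"auser, 1993.
\bibitem[Lu2]{Lu2} G.~Lusztig. Tight monomials in quantized enveloping algebras. Israel Math. Conf. Proc. {\bf 7} (1993).
\bibitem[Ma]{Ma} B.~Marsh. More tight monomials in quantized enveloping algebras. J. Algebra {\bf 204} (1998).
\bibitem[Re]{Re} M.~Reineke. Monomials in canonical bases of quantum groups and quadratic forms. J. Pure Appl. Algebra {\bf 157} (2001).
\bibitem[Ro]{Ro} R.~Rouquier. Quiver Hecke algebras and $2$-Lie algebras. Algebra Colloq. {\bf 19} (2012).
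\bibitem[SZ]{SZ} P.~Sherman, A.~Zelevinsky. Positivity and canonical bases in rank $2$ cluster algebras of finite and affine types. Mosc. Math. J. {\bf 4} (2004).
\bibitem[St]{St} A.~Stephens. A categorification of the positive half of quantum $\mathfrak{sl}_3$ at a prime root of unity. Ph.D. thesis, University of Oregon, 2018.
\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot. Canonical bases and KLR-algebras. J. Reine Angew. Math. {\bf 659} (2011).
\end{thebibliography}

\end{document}
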